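# Uniformly Badly Approximable Multiples and Products of Unipotent Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract –** We ask how many integer multiples of a real number $\xi$ can have their partial quotients bounded by a single constant. We construct $\xi$ and an infinite sequence of pairwise coprime integers, of doubly exponential growth, such that this holds for the multiples of $\xi$ by all products of distinct terms of the sequence. These products number at least $(\log X)^\delta$ up to $X$. In particular, the mixed Littlewood conjecture of de Mathan and Teulié fails for a sequence of doubly exponential growth. For every $K$, we also construct $\xi$ such that the Lagrange constant of $n\xi$ stays away from zero for at least $(\log X)^K$ integers $n\le X$.

## 1. Introduction

Let $\|\cdot\|$ denote the distance to the nearest integer. For a real number $\xi$, set
$$m(\xi)=\inf_{q\ge1}\,q\|q\xi\|,\qquad c(\xi)=\liminf_{q\to\infty}\,q\|q\xi\| .$$
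Both quantities are positive exactly when $\xi$ is an irrational number with bounded partial quotients. The first is comparable to the inverse of the largest partial quotient. The second, the Lagrange constant, is invariant under $GL_2(\mathbf Z)$.

Multiplying $\xi$ by an integer $n$ divides each of them by at most $n$. Einsiedler, Fishman & Shapira [10] proved that some loss is unavoidable: one always has $\inf_n c(n\xi)=0$. This led to the following question (Problem 3.2 of [2]; see also [8]).

**Problem (Badziahin, Bugeaud, Einsiedler & Kleinbock).** *Does $c(n\xi)$ tend to $0$ for every badly approximable number $\xi$?*

A positive answer would imply an older conjecture. Let $\mathcal D=(d_k)_{k\ge0}$ be a sequence of integers $\ge2$. Put $e_0=1$, $e_k=d_0\cdots d_{k-1}$ and
$$|q|_{\mathcal D}=\min\{1/e_k:\ e_k\mid q\}.$$

**Conjecture (de Mathan & Teulié [15]).** *For every real number $\xi$ and every sequence $\mathcal D$,*
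$$\inf_{q\ge1}\ q\,\|q\xi\|\,|q|_{\mathcal D}=0. \tag{1}$$

When $\mathcal D$ is constant and equal to a prime $p$, this is the $p$-adic Littlewood conjecture. In that case the exceptions form a set of Hausdorff dimension zero [11]. Its analogue for power series fails in characteristic 3 [1], and we refer to [4] for recent developments.

Both questions concern the size of the following sets of multipliers.

**Definition 1.1.** *For $\kappa>0$, let $N(\xi,\kappa;X)$ be the number of positive integers $n\le X$ with $c(n\xi)\ge\kappa$. Let $\hat N(\xi,\kappa;X)$ be the number of those with $m(n\xi)\ge\kappa$.*

We have $\hat N\le N$, and the Problem asks whether $N$ is always bounded. We shall see that $\hat N$ can grow at least like a power of $\log X$, with multipliers that have a multiplicative structure, and that $N$ can exceed any prescribed power of $\log X$.

Part 2 collects general facts and earlier results. Our theorems are stated in Part 3. Part 4 shows that certain products of unipotent matrices yield badly approximable numbers. In Part 5 we construct substitutions acting on these products. The key step is Proposition 6.1, which allows the substitutions to be iterated on a fixed finite alphabet. The two theorems are proved in Parts 6 and 7, and Part 8 discusses what remains open.

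## 2. General properties of the multiples

The link between (1) and the function $m$ is elementary.

**Proposition 2.1.** *The infimum in (1) is equal to $\inf_k m(e_k\xi)$.*

*Proof.* If $q=e_kq'$, then $q\|q\xi\||q|_{\mathcal D}\le q'\|q'e_k\xi\|$. Equality holds when $k$ is the largest index with $e_k\mid q$. ∎

The set of real numbers $x$ with $m(x)\ge\kappa$ is closed, invariant under $\mathbf Z$, and contains no rational number. Hence $m(n\xi)\ge\kappa$ cannot hold along a set of integers $n$ for which $n\xi$ is dense modulo 1. By Furstenberg's theorem [12], this rules out the integers $2^i3^j$, of which there are $\asymp(\log X)^2$ up to $X$.

Harrap & Haynes [14] extended this observation. They proved that $\inf q\|q\xi\||q|_{\mathcal D_1}|q|_{\mathcal D_2}=0$ when $\mathcal D_1$ is constant and $\mathcal D_2$ is bounded with terms prime to those of $\mathcal D_1$. They suggested that the same holds for any two sequences.

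There are also restrictions on $\xi$. If its sequence of partial quotients is ultimately recurrent, then $c(n\xi)\ll1/n$ by Theorem 3.3 of [2].

The constructions in the opposite direction involve an unbounded loss. Badziahin & Harrap [3] and Broderick, Fishman & Simmons [7] showed that the decay of $c(n\xi)$ along a subsequence can be made slower than any prescribed rate. Badziahin & Velani [5] found, for every $\mathcal D$, numbers $\xi$ with
$$q\|q\xi\||q|_{\mathcal D}\gg(\log q\,\log\log q)^{-1}.$$
For the doubly exponential sequence $d_k=2^{2^k}$, they obtained
$$q\|q\xi\||q|_{\mathcal D}\gg(\log\log q\,\log\log\log q)^{-1}. \tag{2}$$

## 3. Numbers with many badly approximable multiples

Our main result has no loss at all.

**Theorem 3.1.** *There exist a real number $\xi$, constants $\kappa>0$ and $C>1$, and pairwise coprime integers $d_0,d_1,\ldots\ge2$ with $\log d_k\le C^{k+1}$, such that*
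$$m(n\xi)\ge\kappa$$
*whenever $n$ is a product, possibly empty, of distinct $d_k$. Equivalently,*
$$q\,\|q\xi\|\ \ge\ \kappa\prod_{d_k\mid q}d_k\qquad\text{for every }q\ge1. \tag{3}$$

**Corollary 3.1.** *There exist $\xi$ and $\kappa,\delta>0$ such that $\hat N(\xi,\kappa;X)\ge(\log X)^\delta$ for all large $X$.*

*Proof.* The $2^k$ products formed from $d_0,\ldots,d_{k-1}$ are distinct, and their logarithms are at most $(2C)^k$. ∎

**Corollary 3.2.** *Conjecture (1) fails for a sequence $\mathcal D$ with $\log\log e_k\ll k$. Moreover, if this sequence is split in any way into finitely or infinitely many infinite subsequences $\mathcal D_1,\mathcal D_2,\ldots$, then*
$$q\,\|q\xi\|\prod_i|q|_{\mathcal D_i}\ge\kappa\qquad(q\ge1),$$
*with $\xi$ and $\kappa>0$ independent of the splitting.*

*Proof.* The inverse of $\prod_i|q|_{\mathcal D_i}$ is a product of distinct $d_k$ dividing $q$. Apply (3). ∎

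Thus, for a suitable sequence with the same type of growth as in (2), the right-hand side of (2) can be replaced by a constant.

For Lagrange constants, the multipliers can outnumber the elements of any given finitely generated semigroup.

**Theorem 3.2.** *For every $K>0$, there exist a real number $\xi$ and $\kappa>0$ such that $N(\xi,\kappa;X)\ge(\log X)^K$ for all large $X$.*

The sequence in Theorem 3.1 is unbounded. We prove nothing about (1) for bounded sequences, so the $p$-adic Littlewood conjecture is not settled here.

Several classical ideas enter the proofs. Generating bounded partial quotients by iterating a polynomial identity goes back to the folding lemma of Mendès France [16] and Shallit [17]; see also Cohn [9]. The reduction in Part 6 imitates Belyi's method [6] of shrinking a finite set by successive rational maps. Part 7 uses Routh's algorithm ([13], Chapter XV).

## 4. Products of unipotent matrices

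Vectors are columns, and matrices act on the projective line by homographies. For a vector $v$, define the nilpotent matrix $N_v$ by $N_vx=\det(v,x)\,v$. For a scalar $h$ and an invertible matrix $M$, we have
$$N_{hv}=h^2N_v,\qquad MN_vM^{-1}=\frac{N_{Mv}}{\det M},\qquad \operatorname{tr}(N_uN_v)=-\det(u,v)^2. \tag{4}$$
For $\lambda\in\mathbf Q$ put $\bar\lambda=(\lambda,1)$, and put $\bar\infty=(1,0)$. We write $N_\lambda$ for $N_{\bar\lambda}$, so that
$$N_\lambda=\begin{pmatrix}-\lambda&\lambda^2\\-1&\lambda\end{pmatrix},\qquad N_\infty=\begin{pmatrix}0&1\\0&0\end{pmatrix}.$$

A *letter* is a pair $(\lambda,t)$ with $\lambda\in\mathbf P^1(\mathbf Q)$ and $t\in\mathbf Q^\times$. We call $\lambda$ its *point*. A *word* is a nonempty sequence of letters in which consecutive letters have distinct points. Words are finite unless stated otherwise. The value at $z$ of $W=(\lambda_1,t_1)\cdots(\lambda_n,t_n)$ is
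$$W(z)=(I+t_1zN_{\lambda_1})\cdots(I+t_nzN_{\lambda_n}).$$

**Lemma 4.1.** *Let $E$ be a finite set of letters with at least two distinct points, all different from $\infty$. Let $z$ be a sufficiently large integer such that $tzN_\lambda$ is integral for all $(\lambda,t)\in E$. Then there is $\kappa>0$ with the following properties.*

(i) *If $W$ is a word of length $n$ over $E$, then $x=W(z)\infty$ is a rational number, and $q\|qx\|\ge\kappa$ for $1\le q\le\kappa3^n$.*

(ii) *If $W$ runs through the prefixes of an infinite word over $E$, then $W(z)\infty$ tends to a number $\xi$ with $m(\xi)\ge\kappa$.*

*Proof.* Let $\eta$ be the least distance between two distinct points of letters of $E$. We assume that $|tz|\ge6/\eta$ for all $(\lambda,t)\in E$. Write $\tau_j=t_jz$ and $U_j=I+\tau_jN_{\lambda_j}$. Then
$$\frac1{U_j^{\pm1}x-\lambda_j}=\frac1{x-\lambda_j}\mp\tau_j .$$
So $U_j^{\pm1}$ sends $\infty$, and every $x$ with $|x-\lambda_j|\ge\eta/2$, to within $\eta/4$ of $\lambda_j$.

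Put $W_j=U_1\cdots U_j$, and let $(p_j,q_j)$ be its first column. By induction, $W_j^{-1}\infty$ lies within $\eta/4$ of $\lambda_j$. In particular $q_j\ne0$. Multiplying $W_j$ by $U_{j+1}$ gives
$$q_{j+1}=-\tau_{j+1}q_j\,\bigl(U_{j+1}\infty-W_j^{-1}\infty\bigr),\qquad p_jq_{j+1}-p_{j+1}q_j=-\tau_{j+1}.$$
Since $\lambda_j\ne\lambda_{j+1}$, there is a constant $C$, depending only on $E$ and $z$, such that
$$|q_1|\le C,\qquad 3\le|q_{j+1}/q_j|\le C,\qquad 0<|p_jq_{j+1}-p_{j+1}q_j|\le C .$$
Summing a geometric series, we see that $x=p_n/q_n$ satisfies
$$|x-p_j/q_j|\le C/q_j^2\qquad(1\le j\le n). \tag{5}$$

Let $p,q$ be integers with $1\le q\le3^n/(18C)$. Then $2Cq\le|q_{n-1}|$. Let $j\le n-1$ be the least index with $|q_j|\ge2Cq$. For $i=j$ or $i=j+1$ we have $p/q\ne p_i/q_i$, and in both cases $2Cq\le|q_i|\le2C^3q$. By (5),
$$|qx-p|\ge\frac1{|q_i|}-\frac{Cq}{q_i^2}\ge\frac1{2|q_i|}\ge\frac1{4C^3q}.$$
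This proves (i) with $\kappa=1/(18C^3)$. Assertion (ii) follows from (5) and (i). ∎

## 5. Configurations and substitutions

A *configuration* is a triple $\mathcal C=(L,e,w)$, where $L\subset\mathbf P^1(\mathbf Q)$ is a finite set with at least three elements and $e,w$ are distinct points of $\mathbf P^1(\mathbf Q)\setminus L$. We write $S=L\cup\{e\}$. A *word on $\mathcal C$* is a word whose points lie in $S$.

We evaluate such words at a pair $\mathbf z=(z,y)$ of rational numbers. Put $z_\lambda=z$ for $\lambda\in L$ and $z_e=y$, and set
$$W(\mathbf z)=\prod_j\bigl(I+t_jz_{\lambda_j}N_{\lambda_j}\bigr).$$
We say that $\mathbf z$ is *large* if $\min\{|z|,|y|\}$ is sufficiently large.

**Definition 5.1.** *A substitution from $\mathcal C'=(L',e',w')$ to $\mathcal C=(L,e,w)$ consists of a matrix $A$ over $\mathbf Q(z,y)$, a pair $\Phi=(z',y')$ of elements of $\mathbf Q(z,y)$, and a map $\sigma$ from words on $\mathcal C'$ to words on $\mathcal C$, with the following properties.*

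(S1) *For all large $\mathbf z$, both $A(\mathbf z)$ and $\Phi(\mathbf z)$ are defined, $A(\mathbf z)$ is invertible and sends $w'$ to $w$, and $|z'|\gg|z|$, $|y'|\gg|y|$.*

(S2) *For these $\mathbf z$ and every word $W$ on $\mathcal C'$,*
$$A(\mathbf z)\,W(\Phi(\mathbf z))\,A(\mathbf z)^{-1}=\sigma(W)(\mathbf z).$$

(S3) *The word $\sigma(W)$ is obtained by replacing each letter $(\lambda,t)$ of $W$ by a letter $(\lambda^*,k_\lambda t)$, and inserting letters from a fixed finite set. Here $\lambda^*$ and $k_\lambda$ depend only on $\lambda$, and $(e',t)$ is replaced by $(e,t)$.*

*The substitution is strict if, in addition, $\lambda^*=e$ for every $\lambda$ and $\min\{|z'|,|y'|\}\gg|yz|$.*

Substitutions can be composed. If $(A',\Phi',\sigma')$ goes from $\mathcal C''$ to $\mathcal C'$, then
$$\bigl(A\cdot(A'\circ\Phi),\ \Phi'\circ\Phi,\ \sigma\circ\sigma'\bigr)$$
goes from $\mathcal C''$ to $\mathcal C$. It is strict as soon as one of the two factors is.

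Every $g\in GL_2(\mathbf Q)$ gives a substitution from $\mathcal C'$ to $g\mathcal C'$. Indeed $gN_\lambda g^{-1}=c_\lambda N_{g\lambda}$ with $c_\lambda\in\mathbf Q^\times$, and we take $A=g$ and $\Phi=(z,y/c_{e'})$. We may therefore change coordinates freely.

The multipliers $d_k$ will come from two substitutions whose matrices differ by an integral affine map. Set
$$\mathcal C_0=\bigl(\{-1,-2,-3\},\,0,\,\infty\bigr),\qquad \mathcal C_1=\bigl(\{\pm1,\pm2,\pm3,\tfrac12,\tfrac23,\tfrac34\},\,0,\,\infty\bigr).$$

**Lemma 5.1.** *There are two substitutions from $\mathcal C_0$ to $\mathcal C_1$ with the same map $\Phi$, whose matrices $A^{(0)}$ and $A^{(1)}$ satisfy*
$$(1+z)A^{(1)}=g(z)A^{(0)},\qquad\text{where}\quad g(z)=\begin{pmatrix}(1+z)^2&-z(1+z)\\0&1\end{pmatrix}.$$

*Proof.* Let $B$ be one of the matrices
$$B_0=\begin{pmatrix}1&0\\1&-1\end{pmatrix},\qquad B_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
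They act by $\lambda\mapsto\lambda/(\lambda-1)$ and $\lambda\mapsto-\lambda$. Put $M=I+zB$, so that $\det M=1-z^2$ and $M\bar0=(1-z)\bar0$. We take
$$z'=z(1-z^2),\qquad y'=y\,\frac{1+z}{1-z}.$$
By (4), we have $M(I+ty'N_0)M^{-1}=I+tyN_0$.

Let $\lambda\in\{-1,-2,-3\}$. Then $B\lambda$ differs from $\lambda$, and both belong to the set $L$ of $\mathcal C_1$. We have
$$M\bar\lambda=G_\lambda\bar\lambda,\qquad\text{where}\quad G_\lambda=I+\frac{z\,N_{B\bar\lambda}}{\det(B\bar\lambda,\bar\lambda)}.$$
The matrix $G_\lambda$ is the value of a letter with point $B\lambda$. By (4),
$$M(I+tz'N_\lambda)M^{-1}=G_\lambda(I+tzN_\lambda)G_\lambda^{-1}.$$

Thus conjugation by $M$ keeps each letter with point $0=B0$, and replaces each other letter by three letters with points $B\lambda,\lambda,B\lambda$. Since $B$ is injective, consecutive points remain distinct.

For $B=B_1$ we take $A^{(1)}=M=\operatorname{diag}(1+z,1-z)$. For $B=B_0$ we take
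$$A^{(0)}=(I+zN_1)M=\begin{pmatrix}1&z(1-z)\\0&1-z^2\end{pmatrix}.$$
The additional conjugation puts a letter with point $1=B_0\infty$ at each end. The result is still a word, because $\infty$ is not the point of a letter on $\mathcal C_0$. Both matrices fix $\infty$, and the stated relation follows by multiplication. ∎

These substitutions enlarge the set $L$. The next ones can identify some of its points.

**Lemma 5.2.** *Let $\mathcal C'=(L',e',w')$ be a configuration. Let $f\in\mathbf Q(X)$ have degree 2 and a rational critical point $c\notin S'\cup\{w'\}$. Let $\mathcal C=(L,e,w)$ be a configuration with $w=f(w')$ and such that either*

(a) *$L=f(L')\cup\{f(c)\}$ and $e=f(e')$, or*

(b) *$L=f(S')\cup\{f(c)\}$.*

*Then there is a strict substitution from $\mathcal C'$ to $\mathcal C$.*

Note that in case (b) the point $e$ may be chosen freely outside $L\cup\{w\}$.

*Proof.* The second critical point of $f$ is also rational. After changing coordinates on both sides, we may assume that $f(X)=X^2$ and $c=f(c)=\infty$. Then $e$, $w$ and all points of $S'\cup\{w'\}$ are finite. Write $\omega=w'$, and set
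$$M=\begin{pmatrix}e-z^2&-\omega z^2+\omega^2z-e\omega\\1&z-\omega\end{pmatrix},\qquad T_\lambda=I-(\lambda+\omega)zN_\infty .$$
Direct computation gives $\det M=z\bigl(e-(z-\omega)^2\bigr)$ and, for every $\lambda\in\mathbf Q$,
$$M\bar\lambda=T_\lambda\Bigl((\lambda-\omega)\,\bar e+z\,\overline{\lambda^2}\Bigr). \tag{6}$$
Taking $\lambda=\omega$ shows that $A=T_\omega^{-1}M$ sends $w'$ to $w$.

For $\lambda\in S'$, we write (6) as $M\bar\lambda=h_\lambda T_\lambda V_\lambda\bar e$. If $\lambda^2\ne e$, then $\lambda^2\in L$ and we take
$$h_\lambda=\lambda-\omega,\qquad V_\lambda=I+\frac{z\,N_{\lambda^2}}{(\lambda-\omega)(\lambda^2-e)}.$$
The equality $\lambda^2=e$ occurs only for $\lambda=e'$ in case (a). We then take $h_\lambda=z+\lambda-\omega$ and $V_\lambda=I$.

Define
$$z'=y\det M,\qquad y'=y\det M/h_{e'}^2 .$$
Both are $\gg|yz|$ in absolute value for large $\mathbf z$. By (4),
$$M(I+tz'_\lambda N_\lambda)M^{-1}=T_\lambda V_\lambda\,(I+k_\lambda t\,yN_e)\,V_\lambda^{-1}T_\lambda^{-1},$$
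where $k_\lambda=(\lambda-\omega)^2$ for $\lambda\in L'$ and $k_{e'}=1$.

Now conjugate a word by $A$. The factors $T$ combine, at both ends and between consecutive letters, into matrices
$$T_\lambda^{-1}T_\mu=I+(\lambda-\mu)zN_\infty$$
with $\lambda\ne\mu$ in $S'\cup\{\omega\}$. Each is the value of a letter with point $\infty\in L$. Between two such letters stand either three letters with points $\lambda^2,e,\lambda^2$, or a single letter with point $e$. So we obtain a word on $\mathcal C$, of the form required in (S3). ∎

## 6. Reduction of configurations and proof of Theorem 3.1

To iterate Lemma 5.1, we must return from $\mathcal C_1$ exactly to $\mathcal C_0$. We write $\mathcal C'\to\mathcal C$ when there is a strict substitution from $\mathcal C'$ to $\mathcal C$.

**Lemma 6.1.** *Let $\mathcal C'=(L',e',w')$ be a configuration.*

(i) *If $|L'|\ge4$, then $\mathcal C'\to(L,e,w)$ for some configuration with $|L|=|L'|-1$.*

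(ii) *If $|L'|=3$, there are a set $L$ of three points and a point $w\notin L$ such that $\mathcal C'\to(L,e,w)$ for every $e\notin L\cup\{w\}$.*

*Proof.* We may assume that $0,1,\infty\in L'$. Let $b$ be a fourth point of $L'$ in case (i), and let $b=e'$ in case (ii). Put $\Omega=S'\cup\{w'\}$. For $t\in\mathbf Q^\times$, consider
$$F(X)=\frac{(X-1)(X-t^2)}X .$$
This map has the critical point $t$, and it identifies $X$ with $t^2/X$. Excluding finitely many $t$, we may assume that $t\notin\Omega$ and that $\{0,\infty\}$ is the only pair of points of $\Omega\cup\{t\}$ identified by $F$. Lemma 5.2(a) gives
$$\mathcal C'\to\mathcal C''=\bigl(F(L')\cup\{F(t)\},\,F(e'),\,F(w')\bigr).$$
The set $L''$ has $|L'|$ elements and contains $0=F(1)$ and $\infty=F(0)$.

Next put
$$R=F(t)F(b)=\frac{(b-1)(t-1)^2(t^2-b)}b .$$
This is a square whenever $b(b-1)(t^2-b)$ is one. The smooth conic $u^2=b(b-1)(t^2-b)$ has the rational point $(t,u)=(b,\,b(b-1))$. Hence $R$ is a nonzero square for infinitely many $t\in\mathbf Q$.

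For $\lambda,\mu\in\Omega\setminus\{0,1,\infty\}$, possibly equal, $F(\lambda)F(\mu)$ is an even polynomial in $t$, while $R$ is not. Excluding finitely many more values of $t$, we may assume that none of these products equals $R$.

The map $G(X)=X+R/X$ identifies $X$ with $R/X$. Within $F(\Omega\cup\{t\})$ it therefore identifies exactly two pairs, namely $\{0,\infty\}$ and $\{F(t),F(b)\}$. Its critical point $\sqrt R$ is rational and lies outside that set.

In case (i), apply Lemma 5.2(a) to $G$ and $\mathcal C''$. The new set $L$ has $|L'|-2+1$ elements. In case (ii), the set $S''$ consists of the two identified pairs, and Lemma 5.2(b) gives the assertion. ∎

**Proposition 6.1.** *Let $\mathcal C'$ and $\mathcal C=(L,e,w)$ be configurations with $|L|=3$. Then $\mathcal C'\to\mathcal C$.*

*Proof.* Let $\mathcal A$ be the set of $\omega\in\mathbf Q\setminus\{0,1\}$ such that $\mathcal C'\to(\{0,1,\infty\},e,\omega)$ for every $e\notin\{0,1,\infty,\omega\}$. We must show that $\mathcal A=\mathbf Q\setminus\{0,1\}$. By Lemma 6.1, $\mathcal A$ is nonempty. A change of coordinates shows that it is stable under $\omega\mapsto1-\omega$.

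We first prove that, for $\omega\in\mathcal A$ and $u\in\mathbf Q$,
$$u^2\notin\bigl\{0,\ 1,\ \omega,\ \omega^2,\ (\omega+1)^2/4\bigr\}\quad\Longrightarrow\quad u^2/\omega\in\mathcal A. \tag{7}$$
Put $t=(u-\omega)/(u-1)$. The hypothesis gives $t\notin\{0,1,-1,\omega\}$. The map
$$f(X)=\frac{(X-t)^2}{(1-t)^2X}$$
has the critical point $t$ and satisfies
$$f(t)=0,\qquad f(0)=f(\infty)=\infty,\qquad f(1)=f(t^2)=1,\qquad f(\omega)=u^2/\omega .$$
Since $u^2/\omega\ne1$, we have $t^2\neq\omega$. So $(\{0,1,\infty\},t^2,\omega)$ is a configuration. Applying Lemma 5.2(b) to it proves (7).

Next, let $\omega\in\mathcal A$ and let $\omega_2\ne1$ lie in its class modulo squares. By (7), all but finitely many elements $\omega_1$ of this class belong to $\mathcal A$. For all but finitely many of them, (7) applies again, to $\omega_1$ and $u^2=\omega_1\omega_2$. Hence $\omega_2\in\mathcal A$.

Finally, for every $\omega\in\mathbf Q^\times$, the conic $\omega u^2+v^2=1$ has the rational point $(0,1)$, and therefore has one with $uv\ne0$. Thus $x\mapsto1-x$ exchanges an element of the class of $\omega$ with a square, both different from $0$ and $1$. It follows that $\mathcal A$ meets the class of squares, and then that it meets every class. ∎

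*Proof of Theorem 3.1.* Fix a strict substitution from $\mathcal C_1$ to $\mathcal C_0$, and compose it with those of Lemma 5.1. We obtain two strict substitutions $(A_0,\Phi,\sigma_0)$ and $(A_1,\Phi,\sigma_1)$ from $\mathcal C_1$ to itself. They have the same map $\Phi$, their matrices fix $\infty$, and
$$(1+z)A_1(\mathbf z)=g(z)A_0(\mathbf z). \tag{8}$$

*A finite alphabet.* Let $E_0$ consist of the letters which $\sigma_0$ or $\sigma_1$ may insert, together with the letters $(\lambda,1)$ for $\lambda\in\{-1,1,2,3\}$. Each $\sigma_i$ replaces $(\lambda,t)$ by a letter with point $0$, and leaves letters with point $0$ unchanged. Let $E$ consist of the letters of $E_0$ and their replacements. Then $E$ is finite, and both $\sigma_i$ map words over $E$ to words over $E$.

Choose a large integer $z_0$ such that $tz_0N_\lambda$ has entries in $4\mathbf Z$ for all $(\lambda,t)\in E$. Let $\kappa$ be given by Lemma 4.1. Put
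$$\mathbf z_0=(z_0,z_0),\qquad \mathbf z_{k+1}=(z_{k+1},y_{k+1})=\Phi(\mathbf z_k).$$
If $z_0$ is large enough, strictness gives
$$\min\{|z_{k+1}|,|y_{k+1}|\}\ge\min\{|z_k|,|y_k|\}^{3/2}.$$
So all the $\mathbf z_k$ are defined and large. Since $\Phi$ is a fixed rational map, the logarithmic height of $\mathbf z_k$ grows at most exponentially in $k$.

For $\varepsilon=(\varepsilon_0,\ldots,\varepsilon_{k-1})\in\{0,1\}^k$, put
$$\Pi_\varepsilon=A_{\varepsilon_0}(\mathbf z_0)\cdots A_{\varepsilon_{k-1}}(\mathbf z_{k-1}).$$
This matrix is upper triangular. For every word $W$ over $E$, (S2) gives
$$\Pi_\varepsilon\,W(\mathbf z_k)\,\Pi_\varepsilon^{-1}=W'(z_0), \tag{9}$$
where $W'=\sigma_{\varepsilon_0}\cdots\sigma_{\varepsilon_{k-1}}(W)$ is a word over $E$ at least as long as $W$.

*Integrality.* The right-hand side of (9) is congruent to $I$ modulo 4. Taking $W=(\lambda,1)$, we see that
$$X_\lambda=z_k\,\Pi_\varepsilon N_\lambda\Pi_\varepsilon^{-1}\qquad(\lambda=-1,1,2,3)$$
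has entries in $4\mathbf Z$. By (4), $\operatorname{tr}(X_1X_2)=-z_k^2$. As $z_k$ is rational, it belongs to $4\mathbf Z$. We set
$$d_k=(1+z_k)^2 .$$
These are integers $\ge2$, and $\log d_k\le C^{k+1}$ for some $C$.

The matrix units $E_{11}$ and $E_{12}$ satisfy
$$4E_{11}=2I+N_{-1}-N_1,\qquad 2E_{12}=N_1-2N_2+N_3 .$$
So $z_k\Pi_\varepsilon E_{1j}\Pi_\varepsilon^{-1}$ is integral for $j=1,2$. Since
$$g(z)=I+z(2+z)E_{11}-z(1+z)E_{12},$$
we conclude that
$$\Pi_\varepsilon\,g(z_k)\,\Pi_\varepsilon^{-1}=\begin{pmatrix}d_k&b\\0&1\end{pmatrix}\quad\text{with }b\in\mathbf Z. \tag{10}$$
By (8), changing the entry of index $k$ of a longer string from $0$ to $1$ multiplies the corresponding matrix $\Pi$ on the left by a matrix of the form (10), up to a scalar.

*Coprimality.* Let $j<k$ and take $\varepsilon\in\{0,1\}^k$ with $\varepsilon_j=0$. Changing $\varepsilon_j$ to $1$ divides the lower left entry of $X_\lambda$ by $d_j$, and the new matrix is still integral. So that entry is divisible by $d_j$. As $X_\lambda$ is nilpotent, its diagonal entries are then divisible by $1+z_j$. Hence $d_j$ divides $\operatorname{tr}(X_1X_2)=-z_k^2$, and $d_j$ is prime to $d_k$.

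*The number $\xi$.* For each $k\geq1$, fix a word $W_k$ of length $k$ over $E$. For $\varepsilon\in\{0,1\}^k$, put
$$x_k(\varepsilon)=\Pi_\varepsilon W_k(\mathbf z_k)\,\infty .$$
Since $\Pi_\varepsilon$ fixes $\infty$, (9) and Lemma 4.1(i) give
$$q\,\|q\,x_k(\varepsilon)\|\ge\kappa\qquad(1\le q\le\kappa3^k).$$
Changing the entries of $\varepsilon$ one at a time and using (10), we also get
$$x_k(\varepsilon)\equiv d_0^{\varepsilon_0}\cdots d_{k-1}^{\varepsilon_{k-1}}\ x_k(0,\ldots,0)\pmod 1 .$$

Let $\xi$ be a limit point modulo 1 of the sequence $x_k(0,\ldots,0)$. Fix $q\ge1$ and a product $n$ of distinct $d_j$. Then $q\|qn\,x_k(0,\ldots,0)\|\ge\kappa$ for all large $k$. Passing to the limit gives $q\|qn\xi\|\ge\kappa$. ∎

## 7. Lagrange constants: proof of Theorem 3.2

For Lagrange constants, we only need $n\xi$ to be equivalent under $SL_2(\mathbf Z)$ to a number given by Lemma 4.1. This allows many independent choices at each step.

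In this Part, all letters have point $1$ or $-1$. In the basis $u=(1,1)$, $v=(1,-1)$, the letters $(1,t)$ and $(-1,t)$ have the values
$$\begin{pmatrix}1&-2tz\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\2tz&1\end{pmatrix}. \tag{11}$$

Fix an even integer $r\ge2$. Let $h\in\mathbf Q[z]$ have degree $r$, with $h(0)=1$. Let $P$ and $Q$ be its even and odd parts. We call $h$ *regular* if the Euclidean algorithm applied to $P$ and $Q$ runs through polynomials of all degrees $r,r-1,\ldots,0$. Put
$$M_h(z)=\operatorname{diag}\bigl(h(z),h(-z)\bigr).$$

**Lemma 7.1.** *Let $h$ be regular and put $z'=z\,h(z)h(-z)$. There is a map $\sigma_h$ on words such that*
$$M_h(z)\,W(z')\,M_h(z)^{-1}=\sigma_h(W)(z).$$
*The word $\sigma_h(W)$ is obtained from $W$ by inserting letters from a fixed finite set. It has the same first point and the same last point as $W$.*

*Proof.* By parity, the Euclidean algorithm reads
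$$R_j=s_jzR_{j-1}+R_{j-2}\qquad(1\le j\le r),$$
with $R_r=P$, $R_{r-1}=Q$, $R_0=1$, $R_{-1}=0$ and $s_j\in\mathbf Q^\times$.

We have $M_hu=Pu+Qv$ and $M_hv=Qu+Pv$. By (11), it follows that $M_hu=G_1(z)u$ and $M_hv=G_{-1}(z)v$, where $G_\lambda$ is a word of length $r$ with first point $\lambda$ and last point $-\lambda$. By (4),
$$M_h(I+tz'N_\lambda)M_h^{-1}=G_\lambda(z)\,(I+tzN_\lambda)\,G_\lambda(z)^{-1}.$$
The right-hand side is the value of a word which begins and ends with the point $\lambda$. We concatenate these words. ∎

*Proof of Theorem 3.2.* Regularity is a Zariski open condition on the coefficients of $h$. It is nonempty, as one sees by taking all $s_j$ equal to 1. We can therefore choose distinct positive integers $a_1,\ldots,a_r$ such that the $2^r$ polynomials
$$h_\varepsilon(z)=\prod_{i=1}^r\bigl(1+\varepsilon(i)a_iz\bigr),\qquad\varepsilon\in\{\pm1\}^r,$$
are all regular. Write $h$ for the one with all signs $+$. The product
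$$D(z)=h_\varepsilon(z)h_\varepsilon(-z)=\prod_i(1-a_i^2z^2)$$
does not depend on $\varepsilon$.

Let $E$ consist of the letters inserted by the maps $\sigma_{h_\varepsilon}$ and of the letters $(\pm1,1)$, $(\pm1,2)$. Choose $z_0$ as in Lemma 4.1, and divisible by all nonzero differences of the numbers $\pm a_i$. Put $D_j=D(z_j)$ and $z_{j+1}=z_jD_j$.

Then $D_j\equiv1\pmod{z_j}$, and $D_j$ divides $z_l$ for $l>j$. With the choice of $z_0$, this shows that the integers $1\pm a_iz_j$, for all $i$, $j$ and both signs, are odd and pairwise coprime.

*Connecting words.* Consider the words made of blocks $(1,s)(-1,t)$ with $s,t\in\{1,2\}$. Their values at $z_j$ form a subsemigroup, hence a subgroup, of the finite group $SL_2(\mathbf Z/D_j^2\mathbf Z)$. Taking quotients of blocks, we see that this subgroup contains $I+z_jN_{1}$ and $I+z_jN_{-1}$. Since $2z_j$ is prime to $D_j$, (11) shows that it is the whole group.

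This group acts transitively on unimodular rows. We may therefore choose such words $\Gamma_0,\Gamma_1,\ldots$ successively so that the bottom row $(c_j,c'_j)$ of
$$P_j=\Gamma_0(z_0)M_h(z_0)\cdots\Gamma_{j-1}(z_{j-1})M_h(z_{j-1})\,\Gamma_j(z_j)$$
satisfies
$$c_j\equiv0\pmod{h(-z_j)^2},\qquad c_j'\equiv0\pmod{h(z_j)^2}. \tag{12}$$

Let $\boldsymbol\varepsilon=(\varepsilon_j)_{j\ge0}$ be a sequence in $\{\pm1\}^r$, and write $\sigma_j$ for the map attached to $h_{\varepsilon_j}$. By Lemma 7.1,
$$\Gamma_0\ \sigma_0(\Gamma_1)\ \sigma_0\sigma_1(\Gamma_2)\cdots$$
is an infinite word over $E$. Lemma 4.1(ii) gives a number $\xi_{\boldsymbol\varepsilon}$ with $m(\xi_{\boldsymbol\varepsilon})\ge\kappa$. Let $\xi$ be the number obtained when all signs are $+$.

Assume now that $\varepsilon_j$ has only signs $+$ for $j\ge k$. Put
$$\Pi'=\prod_{j<k}\Gamma_j(z_j)M_{h_{\varepsilon_j}}(z_j),\qquad \Pi=\prod_{j<k}\Gamma_j(z_j)M_h(z_j),$$
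with factors in increasing order of $j$. Since the matrices $M_{h_\varepsilon}$ fix $\infty$, Lemma 7.1 gives $\xi_{\boldsymbol\varepsilon}=\Pi'\Pi^{-1}\xi$.

Let $n$ be the product of the integers $a_i^2z_j^2-1$ over all $(i,j)$ with $\varepsilon_j(i)=-1$. We claim that
$$\Pi'\,\Pi^{-1}\operatorname{diag}(1/n,\,n)\in SL_2(\mathbf Z). \tag{13}$$

The determinant is 1, so we check integrality at each prime $p$. This is clear if $p$ divides no $D_j$ with $j<k$. Otherwise, $p$ divides exactly one integer $1+\eta a_iz_j$ with $\eta=\pm1$, say to order $\nu$.

Isolating the diagonal factors of index $j$, write $\Pi=P_jMR$ and $\Pi'=P'M'R'$. Then $P_j,P'\in GL_2(\mathbf Z_p)$, and $R\equiv R'\equiv I\pmod{p^\nu}$ because $p^\nu\mid z_{j+1}$. Since $p^\nu M'^{-1}$ is $p$-integral, $M'R'R^{-1}M'^{-1}$ belongs to $GL_2(\mathbf Z_p)$. It remains to show that
$$M'M^{-1}\,P_j^{-1}\operatorname{diag}(1/n,\,n)$$
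is $p$-integral. Here $M'M^{-1}=\operatorname{diag}(s,1/s)$ with $s=h_{\varepsilon_j}(z_j)/h(z_j)$.

If $\varepsilon_j(i)=1$, then $s$ and $n$ are $p$-adic units and there is nothing to prove. If $\varepsilon_j(i)=-1$, then $n$ has valuation $\nu$ and $s$ has valuation $-\eta\nu$. For $\eta=-1$, the only condition is that $p^{2\nu}$ divide the lower left entry of $P_j^{-1}$, that is, $p^{2\nu}\mid c_j$. For $\eta=1$, it is that $p^{2\nu}$ divide the upper left entry, that is, $p^{2\nu}\mid c'_j$. Both hold by (12), and (13) is proved.

Thus $n^2\xi$ is equivalent to $\xi_{\boldsymbol\varepsilon}$, and
$$c(n^2\xi)=c(\xi_{\boldsymbol\varepsilon})\ge\kappa .$$
By coprimality, we obtain $2^{rk}$ distinct integers $n^2\le z_k^2$. Since $\log|z_k|\ll(2r+1)^k$, we conclude that
$$N(\xi,\kappa;X)\gg(\log X)^{r\log2/\log(2r+1)} .$$
The exponent exceeds $K$ when $r$ is large. ∎

## 8. Open questions

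The main case left open is that of bounded sequences $\mathcal D$. Our construction cannot reach it as it stands. The proof of Theorem 3.1 shows that every prime factor of $d_j$ divides all later $z_k$, so it never occurs in a later multiplier. It would already be interesting to find a prime $p$ and a number $\xi$ with $\limsup_k m(p^k\xi)>0$.

The exponent $\delta$ of Corollary 3.1 can be computed, but it is small, because Proposition 6.1 composes many substitutions. We do not know whether Theorem 3.2 holds for $\hat N$. The connecting words of Part 7 are chosen by congruences, and give no control over the first partial quotients of $n^2\xi$.

Finally, the constant $\kappa$ in Theorem 3.2 depends on $K$. Can $N(\xi,\kappa;X)$ grow faster than every power of $\log X$ for a fixed pair $(\xi,\kappa)$?
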